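\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title[Triple products on curved surfaces]{Triple products of eigenfunctions on curved surfaces: sharp decay and subconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integral of a product of three Laplace eigenfunctions on a surface of non-vanishing curvature is $O(\lambda^{-1/6})$ if the frequencies are the sides of a non-degenerate triangle of size $\lambda$. The exponent is sharp. In particular, the third moment of eigenfunctions tends to zero on every closed negatively curved surface, as the random wave conjecture predicts. For three Hecke--Maass cusp forms, all of which may vary, we show the subconvex bound $L(\frac12,\varphi_1\times\varphi_2\times\varphi_3)\lesssim T^{5/3+\varepsilon}$ whenever the conductor does not drop. Both results follow from one trilinear oscillatory estimate. Its proof rests on the transversality of resonant interactions and on a frequency dependent time localization.
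\end{abstract}
\maketitle

\section{Introduction and main results}

We consider the triple product
\begin{equation}\label{eq:Triple}
\Lambda_\psi(u_1,u_2,u_3)=\int_M\psi\,u_1u_2u_3\,dA,
\end{equation}
where $M$ is a smooth Riemannian surface without boundary, $\psi\in C_c^\infty(M)$, and $u_j$ is an exact or approximate solution to $(\Delta+\lambda_j^2)u_j=0$. The Gaussian curvature is denoted by $K$. We measure $u_j$ in the norm $X_{\lambda_j}$, where
\begin{equation*}
\|u\|_{X_\mu}=\|u\|_{L^2(M)}+\mu^{-1}\|(\Delta+\mu^2)u\|_{L^2(M)}.
\end{equation*}
For eigenfunctions this is the $L^2$ norm. Three waves can interact resonantly when their frequencies are the sides of a triangle. We assume that the triangle is non-degenerate: with $\lambda=\max_j\lambda_j\geqslant1$ and a fixed $\kappa\in(0,1]$,
\begin{equation}\label{eq:Triangle}
\lambda_i+\lambda_j-\lambda_k\geqslant\kappa\lambda\quad\text{for }\{i,j,k\}=\{1,2,3\}.
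\end{equation}
This implies $\kappa\lambda\leqslant\lambda_j\leqslant\lambda$.

Triple products with two fixed factors were studied by Sarnak \cite{Sarnak} and Bernstein--Reznikov \cite{BR04,BR10}. Wyman \cite{Wyman} found the asymptotics of their mean square over many triples in the range \eqref{eq:Triangle}. For an individual triple, bilinear estimates give $\Lambda_\psi=O(1)$. This cannot be improved on flat tori. Indeed, let $\xi_1+\xi_2+\xi_3=0$ be three shortest vectors of a hexagonal dual lattice, and $u=\sum_j\cos(m\xi_j\cdot x)$. Then $u^2$ and $u^3$ have mean $\frac32$ for every $m\in\N$. We show that curvature forces decay at a polynomial rate:

\begin{theorem}\label{thm:Surface}
Suppose that $K\neq0$ on $\supp\psi$. There is $C=C(M,\psi,\kappa)$ such that, whenever \eqref{eq:Triangle} holds,
\begin{equation}\label{eq:Main}
|\Lambda_\psi(u_1,u_2,u_3)|\leqslant C\lambda^{-\frac16}\prod_{j=1}^3\|u_j\|_{X_{\lambda_j}}.
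\end{equation}
\end{theorem}

The exponent is optimal on every surface:

\begin{theorem}\label{thm:Sharp}
Let $\psi\neq0$. There is $c=c(M,\psi,\kappa)>0$ such that for all frequencies satisfying \eqref{eq:Triangle} with $\lambda$ large enough, there are non-zero $u_j\in C_c^\infty(M)$ with
\begin{equation*}
|\Lambda_\psi(u_1,u_2,u_3)|\geqslant c\lambda^{-\frac16}\prod_{j=1}^3\|u_j\|_{X_{\lambda_j}}.
\end{equation*}
\end{theorem}

On the round sphere the exponent is attained by exact eigenfunctions, see Remark \ref{rem:Sphere}.

The random wave conjecture of Berry \cite{Berry} (see also Hejhal--Rackner \cite{HejhalRackner}) predicts that eigenfunctions on negatively curved surfaces have asymptotically Gaussian value distribution. In particular, their third moment should tend to zero. For Hecke--Maass cusp forms on the modular surface, Watson \cite{Watson} proved this by means of $L$-functions. Huang \cite{Huang} obtained the bound $\lambda^{-1/12+\varepsilon}$ for their third moment against a test function. We know of no earlier proof of decay for all eigenfunctions on a non-arithmetic hyperbolic surface, or in variable negative curvature. Taking $\lambda_1=\lambda_2=\lambda_3$ in Theorem \ref{thm:Surface} settles this case of the conjecture and improves Huang's exponent:

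\begin{corollary}\label{cor:Third}
Let $M$ be a closed surface with nowhere vanishing curvature, or the quotient of the hyperbolic plane by a lattice. Let $\psi\in C_c^\infty(M)$. If $-\Delta u=\lambda^2u$, $\lambda\geqslant1$, and $\|u\|_{L^2}=1$, then
\begin{equation*}
\Big|\int_M\psi\,u^3\,dA\Big|\lesssim_{M,\psi}\lambda^{-\frac16}.
\end{equation*}
\end{corollary}

If the quotient has conical points, one applies the theorem on a relatively compact open subset of the hyperbolic plane.

On arithmetic surfaces, triple products are linked to central values of $L$-functions by the formulas of Watson \cite{Watson} and Ichino \cite{Ichino}. Let $\varphi_1,\varphi_2,\varphi_3$ be Hecke--Maass cusp forms for $\mathrm{SL}_2(\Z)$ with eigenvalues $\frac14+t_j^2$, $t_j>0$, and let $T=\max_jt_j$. The analytic conductor of $L(\frac12,\varphi_1\times\varphi_2\times\varphi_3)$ has size $\prod_{\pm,\pm}(1+|t_1\pm t_2\pm t_3|)^2$. It has its full size $T^8$ if
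\begin{equation}\label{eq:NoDrop}
|t_1\pm t_2\pm t_3|\geqslant\kappa T\quad\text{for all choices of signs},
\end{equation}
and then the convexity bound is $T^{2+\varepsilon}$.

With two of the forms fixed, Bernstein--Reznikov \cite{BR10} proved the bound $T^{5/3+\varepsilon}$ on compact quotients, and Blomer--Jana--Nelson \cite{BJN} reached $T^{4/3+\varepsilon}$; see also Michel--Venkatesh \cite{MV}. Hu--Michel--Nelson \cite{HMN} treat jointly varying forms in the level aspect. Nelson \cite{Nelson} proved subconvexity for $\mathrm U_{n+1}\times\mathrm U_n$ under the analog of \eqref{eq:NoDrop}, by amplification. We are not aware of a subconvex bound for the triple product in which three independent spectral parameters are large. We obtain one in the whole range \eqref{eq:NoDrop}, without amplification:

\begin{theorem}\label{thm:Subconvex}
If \eqref{eq:NoDrop} holds, then for every $\varepsilon>0$
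\begin{equation*}
L(\tfrac12,\varphi_1\times\varphi_2\times\varphi_3)\lesssim_\kappa T^{\frac53}\prod_{j=1}^3L(1,\Ad\varphi_j)\lesssim_{\kappa,\varepsilon}T^{\frac53+\varepsilon}.
\end{equation*}
\end{theorem}

No triangle inequality and no parity condition is needed here. We make no claim when the conductor drops, which is the case relevant to quantum unique ergodicity.

Our strategy has parallels with the work of Sanwal--Schippa \cite{SanwalSchippa} on dispersion-generalized KP-I equations, which builds on Ionescu--Kenig--Tataru \cite{IKT}. They show that three resonant waves are transverse, and measure this by a $3\times3$ determinant. The nonlinear Loomis--Whitney inequality \cite{BCW} then gives a trilinear estimate which is stronger than the bilinear one. The interactions left over are handled by the bilinear estimate on frequency dependent time intervals.

In our setting, the resonant interactions form a three-dimensional manifold, which carries three vector fields $X_1,X_2,X_3$, one for the propagation of each wave. These are pairwise transverse, but $X_1+X_2+X_3=0$. So the Loomis--Whitney determinant vanishes identically, and that inequality cannot be applied. However, the commutator $[X_1,X_3]$ is transverse to the plane of the $X_j$ exactly when $K\neq0$. We exploit this by comparing two interactions which are a time $s$ apart along the flow of $X_3$. For such pairs a non-zero determinant reappears, at first order in $s$. We use it for $|s|\geqslant\lambda^{-1/3}$, and the bilinear estimate for shorter times. The outcome is
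\begin{equation}\label{eq:IntroOsc}
\Big|\int_{\R^3}e^{i\lambda S(x)}a(x)\prod_{j=1}^3f_j(x_j)\,dx\Big|\lesssim\lambda^{-\frac23}\prod_{j=1}^3\|f_j\|_{L^2}
\end{equation}
under an explicit condition on the phase $S$, see Theorem \ref{thm:Oscillatory}. The bilinear estimate alone gives $\lambda^{-1/2}$, which corresponds to the bounds $O(1)$ and $T^{2+\varepsilon}$ above.

Christ \cite{Christ} proved \eqref{eq:IntroOsc} with some exponent larger than $\frac12$, for bounded $f_j$ and analytic phases, under a weaker non-degeneracy condition. Our use of the Cauchy--Schwarz inequality and the splitting at $\lambda^{-1/3}$ follow Li \cite{Li} and Xiao \cite{Xiao}, who estimated the two-dimensional integrals $\iint e^{i\lambda S(x,y)}f(x)g(y)h(x+y)a(x,y)\,dxdy$. That commutators can substitute for transversality is familiar from Tao--Wright \cite{TaoWright}.

\subsubsection*{Organization}
Section \ref{section:Notation} contains notation and linear oscillatory estimates. In Section \ref{section:Sharp}, we construct the example for Theorem \ref{thm:Sharp}. In Section \ref{section:Resonance}, we describe the resonant interactions and prove \eqref{eq:IntroOsc}. Theorem \ref{thm:Surface} is proved in Section \ref{section:Surfaces}, and Theorem \ref{thm:Subconvex} in Section \ref{section:LFunctions}. Two determinant computations are deferred to the Appendix.

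\section{Notation and linear estimates}\label{section:Notation}

We write $A\lesssim B$ if $A\leqslant CB$ with $C$ independent of the frequencies and of the functions being estimated, and $A\sim B$ if also $B\lesssim A$. We fix $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$. A family of functions is \emph{bounded in $C^\infty$} if each derivative is uniformly bounded. All phase functions are real-valued, and all $L$-functions are taken without their archimedean factors.

\subsection{Oscillatory integral operators}
The next two lemmata hold uniformly for phases and amplitudes which are bounded in $C^\infty$ on a fixed ball containing the support of the amplitude.

\begin{lemma}[{H\"ormander \cite{Hormander73}, \cite[Theorem 2.1.1]{Sogge}}]\label{lem:Hormander}
Let $b\in C_c^\infty(\R^n\times\R^n)$, and suppose that $|\det\partial_p\partial_q\Psi|\gtrsim1$ on $\supp b$. Then, for $\mu\geqslant1$,
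\begin{equation*}
\Big|\iint e^{i\mu\Psi(p,q)}b(p,q)F(p)G(q)\,dpdq\Big|\lesssim\mu^{-\frac n2}\|F\|_{L^2}\|G\|_{L^2}.
\end{equation*}
\end{lemma}

We need a standard variant with one extra variable of integration. For a function $\Psi(p,q,z)$ of $p,q\in\R^2$ and $z\in\R$, define the $3\times3$ matrix
\begin{equation*}
\mathcal M(\Psi)=\begin{pmatrix}\partial_p\partial_q\Psi&\partial_p\partial_z\Psi\\ \partial_z\partial_q\Psi&\partial_z^2\Psi\end{pmatrix}.
\end{equation*}

\begin{lemma}\label{lem:Auxiliary}
Let $b\in C_c^\infty(\R^5)$ and $c>0$. Suppose that $|\partial_z\Psi|+|\det\mathcal M(\Psi)|\geqslant c$ on $\supp b$. Then, for $\mu\geqslant1$,
\begin{equation*}
\Big|\iiint e^{i\mu\Psi(p,q,z)}b(p,q,z)F(p)G(q)\,dpdqdz\Big|\lesssim_c\mu^{-\frac32}\|F\|_{L^2}\|G\|_{L^2}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $b_1=b\,\chi(4\partial_z\Psi/c)$. On the support of $b-b_1$ we have $|\partial_z\Psi|\geqslant c/4$. Two integrations by parts in $z$ bound its contribution by $\mu^{-2}\|F\|_{L^2}\|G\|_{L^2}$.

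On $\supp b_1$ we have $|\det\mathcal M(\Psi)|\geqslant c/2$. Choose $\beta\in C_c^\infty(\R)$ with $\int\beta=1$, and write
\begin{equation*}
\int e^{i\mu\Psi(p,q,z)}b_1(p,q,z)\,dz=\iint e^{i\mu\Psi(p,q,z_1+z_2)}b_1(p,q,z_1+z_2)\beta(z_1)\,dz_1dz_2.
\end{equation*}
The new amplitude is supported in $|z_1|,|z_2|\leqslant C$. The mixed Hessian of the new phase with respect to $(p,z_1)$ and $(q,z_2)$ is $\mathcal M(\Psi)$. We apply Lemma \ref{lem:Hormander} with $n=3$ to $F(p)\mathbf 1_{|z_1|\leqslant C}$ and $G(q)\mathbf 1_{|z_2|\leqslant C}$.
\end{proof}

\subsection{Spectral clusters}
Let $M$ be a closed surface with distance function $d$. Let $D=\sqrt{-\Delta}$ and $\Pi_k=\mathbf 1_{[k,k+1)}(D)$ for integers $k\geqslant0$. By \cite{Hormander68},
\begin{equation}\label{eq:Sup}
\|\Pi_ku\|_{L^\infty}\lesssim(1+k)^{\frac12}\|\Pi_ku\|_{L^2}.
\end{equation}
We also use the following parametrix.

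\begin{lemma}[{\cite[Lemma 5.1.3]{Sogge}, see also \cite{BGT}}]\label{lem:Parametrix}
There is $C_1=C_1(M)$ such that the following holds for small $\delta>0$. Let $\rho(\tau)=\int e^{it\tau}\beta(t)\,dt$ with $\beta\in C_c^\infty((\delta,2\delta))$. For $k\geqslant1$, the kernel of $\rho(D-k)$ is
\begin{equation*}
k^{\frac12}e^{-ikd(x,y)}a_k(x,y)+O(k^{-10}).
\end{equation*}
The amplitudes $a_k$ are bounded in $C^\infty(M\times M)$ and vanish unless $\delta/C_1\leqslant d(x,y)\leqslant C_1\delta$.
\end{lemma}

\section{Sharpness of the exponent}\label{section:Sharp}

The example consists of three beams of width $\lambda^{-1/3}$ crossing at one point.

\begin{proof}[Proof of Theorem \ref{thm:Sharp}]
Fix $x_0$ with $\psi(x_0)\neq0$. By \eqref{eq:Triangle}, there are unit vectors $e_j\in T_{x_0}M$ with $\sum_j\lambda_je_j=0$, and the angles between them stay away from $0$ and $\pi$.

Let $(p_j,q_j)$ be Fermi coordinates along the geodesic through $x_0$ orthogonal to $e_j$. Thus $p_j$ is the signed distance to this geodesic, and $q_j$ is the arc length from $x_0$ to the foot point. The metric has the form $dp_j^2+G_j^2dq_j^2$. Moreover, $\nabla p_j(x_0)=e_j$, and the Hessian of $p_j$ vanishes at $x_0$. Hence, on a fixed small ball around $x_0$,
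\begin{equation}\label{eq:PhaseMatching}
\Big|\sum_j\lambda_jp_j(x)\Big|\lesssim\lambda\,d(x,x_0)^3,\qquad d(x,x_0)\sim|q_1(x)|+|q_2(x)|.
\end{equation}
With small constants $\delta,c_0>0$ and $r=c_0\lambda^{-1/3}$, we set
\begin{equation*}
u_j=e^{i\lambda_jp_j}A_j,\qquad A_j=r^{-\frac12}\chi(p_j/\delta)\chi(q_j/r).
\end{equation*}
Since $|\nabla p_j|=1$,
\begin{equation*}
(\Delta+\lambda_j^2)u_j=e^{i\lambda_jp_j}\big(2i\lambda_j\partial_{p_j}A_j+i\lambda_j(\Delta p_j)A_j+\Delta A_j\big).
\end{equation*}
This is $O((\lambda+r^{-2})r^{-1/2})$ and is supported in a set of area $O(r)$. For large $\lambda$ we have $r^{-2}\leqslant\lambda$, so that $\|u_j\|_{X_{\lambda_j}}\lesssim1$.

The function $A_1A_2A_3\geqslant0$ is supported in a ball of radius $O(r)$ around $x_0$. It equals $r^{-3/2}$ on a ball of comparable radius. On its support, the phase in \eqref{eq:PhaseMatching} is $O(c_0^3)$ and $\psi=\psi(x_0)+O(r)$. For small $c_0$ we conclude that $|\Lambda_\psi(u_1,u_2,u_3)|\gtrsim r^{1/2}\sim\lambda^{-1/6}$.
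\end{proof}

\section{Resonance, transversality, and the trilinear estimate}\label{section:Resonance}

Let $S$ be a smooth function of $x\in\R^3$. Subscripts on $S$ denote partial derivatives. In the integral \eqref{eq:IntroOsc}, three wave packets resonate at $x$ if the $j$-th one has position $x_j$ and frequency $-\lambda S_j(x)$. Suppose that $S_{12},S_{13},S_{23}\neq0$. Then $x\mapsto(x_j,S_j(x))$ is a submersion, and its fibers are the integral curves of $X_j$, where
\begin{equation}\label{eq:Fields}
X_1=S_{13}\partial_2-S_{12}\partial_3,\quad X_2=S_{12}\partial_3-S_{23}\partial_1,\quad X_3=S_{23}\partial_1-S_{13}\partial_2.
\end{equation}
Any two of these fields are linearly independent, and their sum is zero. They span the kernel of the one-form
\begin{equation*}
\vartheta=\frac{dx_1}{S_{23}}+\frac{dx_2}{S_{13}}+\frac{dx_3}{S_{12}}.
\end{equation*}
We define the function $\mathfrak c(S)$ by
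\begin{equation*}
\vartheta\wedge d\vartheta=\mathfrak c(S)\,dx_1\wedge dx_2\wedge dx_3.
\end{equation*}
Thus $\mathfrak c(S)\neq0$ if and only if $X_1$, $X_3$, and $[X_1,X_3]$ are linearly independent.

\begin{theorem}\label{thm:Oscillatory}
Let $S$ and $a$ range over families bounded in $C^\infty(\R^3)$, with $a$ supported in a fixed ball. Suppose that, for some $c>0$,
\begin{equation}\label{eq:Nondegenerate}
\min\big(|S_{12}|,|S_{13}|,|S_{23}|,|\mathfrak c(S)|\big)\geqslant c\quad\text{on }\supp a.
\end{equation}
Then \eqref{eq:IntroOsc} holds uniformly for $\lambda\geqslant1$.
\end{theorem}

Of course, it suffices that $S$ is defined on a fixed neighborhood of $\supp a$.

\begin{proof}
We write the variables as $(x,y,z)$ and normalize $\|f_1\|_{L^2}=\|f_2\|_{L^2}=1$. By a partition of unity, we can suppose that $a$ is supported in a cube $Q$ of side length $\delta_0$ on which \eqref{eq:Nondegenerate} holds with $c/2$. The small constant $\delta_0$ is chosen below. Let
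\begin{equation*}
(\mathcal T_xf_2)(z)=\int e^{i\lambda S(x,y,z)}a(x,y,z)f_2(y)\,dy.
\end{equation*}
Since $|S_{23}|\gtrsim1$, Lemma \ref{lem:Hormander} gives the bilinear estimate
\begin{equation}\label{eq:Bilinear}
\sup_x\|\mathcal T_xf_2\|_{L^2}\lesssim\lambda^{-\frac12}.
\end{equation}
By the Cauchy--Schwarz inequality in $z$, it suffices to show
\begin{equation}\label{eq:Doubled}
I:=\Big\|\int f_1(x)\,\mathcal T_xf_2\,dx\Big\|_{L^2}^2\lesssim\lambda^{-\frac43}.
\end{equation}

Let $F(x,s)=f_1(x+s)\overline{f_1(x)}$ and $G(y,t)=f_2(y+t)\overline{f_2(y)}$. Both have norm $1$ in $L^2(\R^2)$. Expanding the square, we find
\begin{equation*}
\begin{split}
I&=\iint F(x,s)\,\langle\mathcal T_{x+s}f_2,\mathcal T_xf_2\rangle\,dxds\\
&=\int_{\R^5}e^{i\lambda[S(x+s,y+t,z)-S(x,y,z)]}a(x+s,y+t,z)\overline{a(x,y,z)}\,F(x,s)G(y,t).
\end{split}
\end{equation*}
The phase is stationary in $z$ when $(x,y,z)$ and $(x+s,y+t,z)$ lie on the same integral curve of $X_3$. So $s$ plays the role of time for the third wave. We localize it to the frequency dependent scale
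\begin{equation*}
r=\lambda^{-\frac13}.
\end{equation*}
With $\chi_1(\sigma)=\chi(\sigma)-\chi(2\sigma)$, we insert
\begin{equation*}
1=\chi(s/r)+\sum_{U\in\{2r,4r,\dots\}}\chi_1(s/U),
\end{equation*}
and write accordingly $I=I_0+\sum_UI_U$. On the support of $\chi_1(s/U)$ we have $U/2\leqslant|s|\leqslant2U$. Hence only $U\leqslant2\delta_0$ contribute.

\medskip
\noindent$\bullet$ \underline{Short times}: By \eqref{eq:Bilinear},
\begin{equation*}
|I_0|\lesssim\lambda^{-1}\int_{|s|\leqslant2r}\int|f_1(x+s)||f_1(x)|\,dxds\lesssim\lambda^{-1}r=\lambda^{-\frac43}.
\end{equation*}

\medskip
\noindent$\bullet$ \underline{Long times, $|t|\gg U$}: We split $I_U=I_U'+I_U''$ by inserting $1-\chi(t/(C_0U))$ and $\chi(t/(C_0U))$, respectively. The $z$-derivative of the phase, divided by $\lambda$, is
\begin{equation*}
\int_0^1(sS_{13}+tS_{23})(x+\theta s,y+\theta t,z)\,d\theta.
\end{equation*}
The function $S_{23}$ has constant sign on $Q$, and $|S_{23}|\geqslant c/2$ there. We fix $C_0$ so large, independently of $\delta_0$, that this expression has modulus at least $c|t|/4$ when $|s|\leqslant2U$ and $|t|\geqslant C_0U$. Its $z$-derivatives are then $O(|t|)$. Four integrations by parts in $z$ give $|I_U'|\lesssim(\lambda U)^{-4}$. Hence $\sum_U|I_U'|\lesssim\lambda^{-8/3}$.\medskip
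\noindent$\bullet$ \underline{Long times, $|t|\lesssim U$}: We substitute $s=U\sigma$ and $t=U\tau$ to find
\begin{equation*}
I_U''=U^2\int_{\R^5}e^{i\lambda U\Psi_U}\,b_U\,F(x,U\sigma)G(y,U\tau)\,dxd\sigma dyd\tau dz,
\end{equation*}
where
\begin{equation*}
\begin{split}
\Psi_U&=\int_0^1(\sigma S_1+\tau S_2)(x+\theta U\sigma,y+\theta U\tau,z)\,d\theta,\\
b_U&=a(x+U\sigma,y+U\tau,z)\overline{a(x,y,z)}\chi_1(\sigma)\chi(\tau/C_0).
\end{split}
\end{equation*}
The amplitudes $b_U$ are supported in a fixed ball. On this ball, $b_U$ and $\Psi_U$ are bounded in $C^\infty$, and $\Psi_U=\Psi_0+O(U)$ in $C^2$, with $\Psi_0=\sigma S_1+\tau S_2$.

We check the hypothesis of Lemma \ref{lem:Auxiliary} with $p=(x,\sigma)$ and $q=(y,\tau)$. Writing $V=\sigma\partial_1+\tau\partial_2$, we have
\begin{equation}\label{eq:Matrix}
\partial_z\Psi_0=\sigma S_{13}+\tau S_{23},\qquad
\mathcal M(\Psi_0)=\begin{pmatrix}VS_{12}&S_{12}&VS_{13}\\ S_{12}&0&S_{13}\\ VS_{23}&S_{23}&VS_{33}\end{pmatrix}.
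\end{equation}
The determinant is linear in $V$. In the Appendix we show that for $V=X_3$ it equals $-(S_{12}S_{13}S_{23})^2\mathfrak c(S)$. Since
\begin{equation*}
V=\frac{\sigma}{S_{23}}X_3+\frac{\partial_z\Psi_0}{S_{23}}\,\partial_2,
\end{equation*}
it follows that
\begin{equation*}
\det\mathcal M(\Psi_0)=-\sigma S_{12}^2S_{13}^2S_{23}\,\mathfrak c(S)+O(|\partial_z\Psi_0|).
\end{equation*}
On $\supp b_U$ we have $|\sigma|\geqslant\frac12$. Therefore $|\partial_z\Psi_0|+|\det\mathcal M(\Psi_0)|\gtrsim1$ there, with a constant independent of $\delta_0$. We choose $\delta_0$ so small that the same holds for $\Psi_U$ whenever $U\leqslant2\delta_0$.

The functions $F(x,U\sigma)$ and $G(y,U\tau)$ have $L^2$ norm $U^{-1/2}$. Lemma \ref{lem:Auxiliary} with $\mu=\lambda U\geqslant1$ yields
\begin{equation*}
|I_U''|\lesssim U^2(\lambda U)^{-\frac32}U^{-1}=\lambda^{-\frac32}U^{-\frac12}.
\end{equation*}
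The sum over $U\geqslant r$ is $O(\lambda^{-3/2}r^{-1/2})=O(\lambda^{-4/3})$. This proves \eqref{eq:Doubled}.
\end{proof}

\section{Triple products on curved surfaces}\label{section:Surfaces}

We deduce Theorem \ref{thm:Surface} from the following estimate for spectral clusters.

\begin{proposition}\label{prop:Clusters}
Let $M$ be closed, and suppose that $K\neq0$ on $\supp\psi$. Let $k_1,k_2,k_3$ be integers satisfying \eqref{eq:Triangle} with $\lambda=\max_jk_j$, and let $v_j=\Pi_{k_j}v_j$. Then
\begin{equation*}
|\Lambda_\psi(v_1,v_2,v_3)|\lesssim\lambda^{-\frac16}\prod_{j=1}^3\|v_j\|_{L^2}.
\end{equation*}
\end{proposition}

\subsection{The phase function}
We fix $\delta>0$ so small that Lemma \ref{lem:Parametrix} applies, and that $4C_1\delta$ is less than the injectivity radius. We also require that for $0<d(x,y)\leqslant4C_1\delta$ the Hessian of $d(\cdot,y)$ at $x$ is positive in the direction orthogonal to $\nabla_xd$. Recall that this Hessian annihilates $\nabla_xd$.

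Fix $x_0\in M$. For $s_j\in[\delta/(2C_1),2C_1\delta]$ and $\omega_j\in\R/2\pi\Z$, let $y_j(\omega_j)$ be the point with geodesic polar coordinates $(s_j,\omega_j)$ around $x_0$. Let $B$ be a closed ball around $x_0$ of radius much smaller than $\delta$. By the Gauss lemma and continuity, we can choose the radius so that the geodesic from any $x\in B$ to $y_j(\omega_j)$ meets the circle $y_j$ transversally there. For weights $\alpha_j>0$ satisfying the strict triangle inequalities, we define
\begin{equation}\label{eq:Phi}
\Phi(x,\omega)=\sum_{j=1}^3\alpha_j\,d(x,y_j(\omega_j)).
\end{equation}
The resonance condition is $\nabla_x\Phi=0$. The next lemma shows that it implies the transversality needed in Theorem \ref{thm:Oscillatory}.

\begin{lemma}\label{lem:Geometry}
Suppose that $x^*\in B$ and $\nabla_x\Phi(x^*,\omega^*)=0$. Then this critical point is non-degenerate. Let $x(\omega)$ be the nearby critical point for $\omega$ close to $\omega^*$, and $S(\omega)=\Phi(x(\omega),\omega)$. Then $S_{12},S_{13},S_{23}\neq0$ at $\omega^*$. Moreover, $\mathfrak c(S)(\omega^*)\neq0$ if and only if $K(x^*)\neq0$.
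\end{lemma}

\begin{proof}
Let $e_j=\nabla_xd(x,y_j(\omega_j))$ at $x=x(\omega)$. These are unit vectors with $\sum_j\alpha_je_j=0$. By the strict triangle inequalities, they are pairwise linearly independent. The angles between them are determined by $\alpha$. Hence, for $\omega$ near $\omega^*$, we have $e_j=R_je_3$ with rotations $R_j$ through fixed angles, and $\sum_j\alpha_jR_j=0$.

Let $J$ be the rotation by $\pi/2$, and $\nu_j=Je_j$. The Hessian of $\Phi$ in $x$ is
\begin{equation*}
H=\sum_jh_j\,\nu_j\otimes\nu_j,\qquad h_j>0,
\end{equation*}
which is positive definite.

\medskip
\noindent\emph{Mixed derivatives.} Let $n_j=\alpha_j\partial_{\omega_j}\nabla_xd(x,y_j(\omega_j))$. This vector is orthogonal to $e_j$, because $|\nabla_xd|=1$. It is non-zero, because $\exp_x$ is a diffeomorphism on the relevant ball and $y_j'$ is transverse to the geodesic from $x$. So $n_j$ is a non-zero multiple of $\nu_j$. Differentiating $\nabla_x\Phi(x(\omega),\omega)=0$ gives $\partial_{\omega_i}x=-H^{-1}n_i$. We also have
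\begin{equation}\label{eq:Momentum}
S_j(\omega)=\alpha_j\,\partial_{\omega_j}d(x,y_j(\omega_j))\big|_{x=x(\omega)}.
\end{equation}
Therefore $S_{ij}=-\langle H^{-1}n_i,n_j\rangle$ for $i\neq j$. In two dimensions, $J^{\top}H^{-1}J=H/\det H$. Thus, for $\{i,j,k\}=\{1,2,3\}$,
\begin{equation*}
\langle H^{-1}\nu_i,\nu_j\rangle=\frac{\langle He_i,e_j\rangle}{\det H}=\frac{h_k\langle\nu_k,e_i\rangle\langle\nu_k,e_j\rangle}{\det H}\neq0.
\end{equation*}

\medskip
\noindent\emph{The commutator.} Consider the map $\Theta(\omega)=(x(\omega),e_3)$ into the unit tangent bundle $SM$. It has a smooth local inverse. Indeed, given $(x,e)$ near $\Theta(\omega^*)$, let $y_j(\omega_j)$ be the point where the geodesic from $x$ with initial velocity $-R_je$ meets the circle $y_j$. By transversality, $\omega$ depends smoothly on $(x,e)$. Since $\sum_j\alpha_jR_je=0$, we have $\Theta(\omega)=(x,e)$. We use $\Theta$ to identify $\omega$ with a point of $SM$.

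Let $E_j$ be the vector field on $SM$ whose flow moves $x$ along the geodesic with velocity $R_je$, and moves $e$ by parallel transport. Rotations commute with parallel transport. So along this flow the geodesic through $x$ in the direction $R_je$ does not change, and $\omega_j$ is constant. By \eqref{eq:Momentum} and the first variation formula, $S_j$ depends only on the inner product of $y_j'(\omega_j)$ with the unit tangent of this geodesic at $y_j(\omega_j)$. Hence $S_j$ is constant as well. It follows that $E_j$ is a non-zero multiple of the field $X_j$ from \eqref{eq:Fields}.

The fields $E_1$ and $E_3$ span the horizontal plane of the Levi-Civita connection. Consequently, $\vartheta=m\varpi$, where $\varpi$ is the connection form and $m$ is a non-vanishing function. The structure equation $d\varpi=-K\,dA$ gives
\begin{equation*}
\vartheta\wedge d\vartheta=-m^2K\,\varpi\wedge dA.
\end{equation*}
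Since $\varpi\wedge dA$ is a volume form on $SM$, the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Clusters}}
By a partition of unity, we can suppose that $\psi$ is supported in a ball $B$ as above. In Lemma \ref{lem:Parametrix} we take $\beta\geqslant0$, $\beta\neq0$, and $\delta\leqslant\frac12$. Then $\operatorname{Re}\rho>0$ on $[0,1]$. Hence $v_j=\rho(D-k_j)f_j$ with $\|f_j\|_{L^2}\lesssim\|v_j\|_{L^2}$. We normalize $\|f_j\|_{L^2}=1$, insert the parametrix, and use polar coordinates around $x_0$. With $\alpha_j=k_j/\lambda$, this gives
\begin{equation}\label{eq:Representation}
\begin{split}
\Lambda_\psi(v_1,v_2,v_3)&=(k_1k_2k_3)^{\frac12}\iint\mathcal K(\omega)\prod_{j=1}^3f_j(s_j,\omega_j)\,d\omega\,ds+O(\lambda^{-9}),\\
\mathcal K(\omega)&=\int e^{-i\lambda\Phi(x,\omega)}A(x,\omega)\,dA(x).
\end{split}
\end{equation}
The phase $\Phi$ depends smoothly on the parameters $(\alpha,s)$. These range over a compact set on which the $\alpha_j$ satisfy the strict triangle inequalities. The amplitudes $A$ depend on $(k_1,k_2,k_3,s)$, are bounded in $C^\infty$, and vanish for $x\notin\supp\psi$.

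We claim that, uniformly in the parameters,
\begin{equation}\label{eq:KernelBound}
\Big|\int\mathcal K(\omega)\prod_{j=1}^3g_j(\omega_j)\,d\omega\Big|\lesssim\lambda^{-\frac53}\prod_{j=1}^3\|g_j\|_{L^2}.
\end{equation}
By compactness and a partition of unity, it suffices to prove this when $(x,\omega,\alpha,s)$ is confined to a small neighborhood of a given point $(x^*,\omega^*,\alpha^*,s^*)$ with $x^*\in\supp\psi$. There are two cases.

\medskip
\noindent$\bullet$ \underline{$\nabla_x\Phi\neq0$ at this point}: Integration by parts in $x$ gives $\mathcal K=O(\lambda^{-2})$, which suffices.

\medskip
\noindent$\bullet$ \underline{$\nabla_x\Phi=0$ at this point}: By Lemma \ref{lem:Geometry}, the critical point is non-degenerate. The method of stationary phase with parameters \cite[Corollary 1.1.8]{Sogge} gives
\begin{equation*}
\mathcal K(\omega)=\lambda^{-1}e^{-i\lambda S(\omega)}a(\omega),
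\end{equation*}
with amplitudes $a$ bounded in $C^\infty$ and supported near $\omega^*$. Since $K(x^*)\neq0$, Lemma \ref{lem:Geometry} and continuity show that $-S$ satisfies \eqref{eq:Nondegenerate}, uniformly on a small neighborhood. Theorem \ref{thm:Oscillatory} yields \eqref{eq:KernelBound}.

\medskip
Finally, $\int\|f_j(s_j,\cdot)\|_{L^2}\,ds_j\lesssim1$. So \eqref{eq:Representation} and \eqref{eq:KernelBound} give the bound $\lambda^{3/2-5/3}=\lambda^{-1/6}$. \qed

\subsection{Proof of Theorem \ref{thm:Surface}}
For bounded $\lambda$, the estimate follows from interior elliptic regularity. So let $\lambda$ be large. By a partition of unity, we can suppose that $\psi$ is supported in a small coordinate disc. Let $\zeta$ be a cutoff to a slightly larger disc with $\zeta=1$ on $\supp\psi$. Caccioppoli's inequality gives $\|\nabla u_j\|_{L^2(\supp\zeta)}\lesssim\lambda\|u_j\|_{X_{\lambda_j}}$, and therefore $\|\zeta u_j\|_{X_{\lambda_j}}\lesssim\|u_j\|_{X_{\lambda_j}}$. A neighborhood of $\supp\zeta$ embeds isometrically into a closed surface. Hence we can suppose that $M$ is closed.

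We normalize $\|u_j\|_{X_{\lambda_j}}=1$. With $w_k=1+|k^2-\lambda_j^2|/\lambda_j$, the spectral theorem gives
\begin{equation*}
\sum_kw_k^2\|\Pi_ku_j\|_{L^2}^2\lesssim1.
\end{equation*}
Moreover, $\sum_kw_k^{-2}\lesssim1$ and $\sum_k(1+k)w_k^{-2}\lesssim\lambda$. By the Cauchy--Schwarz inequality and \eqref{eq:Sup},
\begin{equation}\label{eq:Summable}
\sum_k\|\Pi_ku_j\|_{L^2}\lesssim1,\qquad\sum_k\|\Pi_ku_j\|_{L^\infty}\lesssim\lambda^{\frac12}.
\end{equation}
Let $u_j'=\sum_{|k-\lambda_j|\leqslant\kappa\lambda/10}\Pi_ku_j$. Then $\|u_j-u_j'\|_{L^2}\lesssim\lambda^{-1}$. H\"older's inequality in $L^2\times L^2\times L^\infty$ gives
\begin{equation}\label{eq:Reduction}
\Lambda_\psi(u_1,u_2,u_3)=\Lambda_\psi(u_1',u_2',u_3')+O(\lambda^{-\frac12}).
\end{equation}
The triples $(k_1,k_2,k_3)$ which occur on the right-hand side satisfy \eqref{eq:Triangle} with $\kappa/2$. We apply Proposition \ref{prop:Clusters} to each of them and sum by \eqref{eq:Summable}. \qed

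\begin{remark}\label{rem:Sphere}
On the unit sphere, $\Pi_k$ projects onto the spherical harmonics of degree $k$. We apply \eqref{eq:Summable} and \eqref{eq:Reduction} to the functions from Theorem \ref{thm:Sharp}, with $\psi=1$ and $\lambda_j=\lambda$. This shows that for every large $\lambda$ there are $L^2$-normalized spherical harmonics $Y_1,Y_2,Y_3$, with degrees in $[0.9\lambda,1.1\lambda]$, such that $|\int Y_1Y_2Y_3|\gtrsim\lambda^{-1/6}$.
\end{remark}

\section{Subconvexity for triple product $L$-functions}\label{section:LFunctions}

In this section we prove Theorem \ref{thm:Subconvex}. We work in the circle model, like Bernstein--Reznikov \cite{BR04,BR10}. The new point is to test the period against a piece of the invariant kernel, and to apply Theorem \ref{thm:Oscillatory} at each point of the quotient.

\subsection{Automorphic periods}
Let $G=\mathrm{PSL}_2(\R)$ and $X=\mathrm{PSL}_2(\Z)\backslash G$. Let $V_j$ be the space of smooth even functions on $\R^2\setminus\{0\}$ which are homogeneous of degree $-1+2it_j$. The group acts by $(\pi_j(g)f)(v)=f(vg)$. Restriction to $v=(\cos\theta,\sin\theta)$ identifies $V_j$ with $C^\infty(\R/\pi\Z)$. The action is unitary for the measure $d\theta/\pi$, and $\mathbf e_k=e^{2ik\theta}$, $k\in\Z$, is an orthonormal basis.

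The form $\varphi_j$ gives an isometric $G$-equivariant map $\iota_j:V_j\to C^\infty(X)\cap L^2(X)$, which sends $\mathbf e_0$ to a multiple of $\varphi_j$. For $F\in C^\infty((\R/\pi\Z)^3)$ with Fourier coefficients $\hat F(k)$, we define
\begin{equation}\label{eq:Period}
\ell(F)=\int_X\sum_{k\in\Z^3}\hat F(k)\prod_{j=1}^3\iota_j(\mathbf e_{k_j})(g)\,dg.
\end{equation}
Convergence follows from Lemma \ref{lem:Sobolev} below.

We use Ichino's formula \cite[Theorem 1.1]{Ichino}, with spherical vectors at all finite places. It states that for an absolute constant $c_0>0$,
\begin{equation}\label{eq:Ichino}
|\ell(F)|^2=c_0\,\frac{L(\frac12,\varphi_1\times\varphi_2\times\varphi_3)}{\prod_jL(1,\Ad\varphi_j)}\int_{\mathrm{PGL}_2(\R)}\langle\pi(g)F,F\rangle\,dg.
\end{equation}
Here $\pi=\pi_1\otimes\pi_2\otimes\pi_3$. Matrices of determinant $-1$ act on $V_j$ by the same formula as before, up to a sign given by the parity of $\varphi_j$. The identity extends from trigonometric polynomials to smooth $F$ by continuity. Indeed, $|\langle\pi_j(g)\mathbf e_k,\mathbf e_l\rangle|$ is bounded by the Harish-Chandra function, whose cube is integrable.

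The next lemma is an instance of the Sobolev trace method of \cite{BR02}. Let
\begin{equation*}
N_j(g)^2=\sum_{k\in\Z}\frac{|\iota_j(\mathbf e_k)(g)|^2}{1+k^2/T^2}.
\end{equation*}

\begin{lemma}\label{lem:Sobolev}
We have $\int_XN_j^3\,dg\lesssim T^{3/2}$, with an absolute constant.
\end{lemma}

\begin{proof}
We omit the index $j$. Let $\|f\|_T^2=\sum_k(1+k^2/T^2)|\hat f(k)|^2$. By duality,
\begin{equation*}
N(g)=\sup\{|\iota(f)(g)|:\|f\|_T\leqslant1\}.
\end{equation*}
Fix a compact symmetric neighborhood $\Omega$ of the identity in $G$. For $h\in\Omega$, the operator $\pi(h)$ is the composition with a diffeomorphism of the circle, followed by multiplication with $J_h^{-1+2it}$, where $J_h$ is smooth and positive. Since $t\leqslant T$ and $T\geqslant1$, it follows that $\|\pi(h)f\|_T\lesssim\|f\|_T$. As $\iota(f)(gh)=\iota(\pi(h)f)(g)$, we obtain
\begin{equation}\label{eq:LocallyConstant}
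N(g)\lesssim N(gh)\quad\text{for }h\in\Omega.
\end{equation}

Let $y(g)\geqslant\sqrt3/2$ be the height of the point in the standard fundamental domain which lies below $g\in X$. We claim that for $f=\iota(\mathbf e_k)$ and $Y\geqslant1$,
\begin{equation}\label{eq:Cusp}
\int_{y(g)\geqslant Y}|f|^2\,dg\lesssim Y^{-\frac12}\log(eY).
\end{equation}
For $k=0$ this is due to Soundararajan \cite{Sound}, and his proof applies to every weight, as we now recall. Let $a(n)$ be the Hecke eigenvalues of $\varphi$, and $\Sigma(x)=\sum_{1\leqslant n\leqslant x}|a(n)|^2$. By \cite[Theorem 3]{Sound},
\begin{equation*}
\Sigma(x/Y)\leqslant10^8\,Y^{-\frac12}\log(eY)\,\Sigma(x)\quad\text{for }Y\geqslant1.
\end{equation*}
The function $f$ is a Hecke eigenform of weight $2k$ with the same eigenvalues. Its Fourier expansion therefore has the form
\begin{equation*}
\sum_{n\neq0}a(|n|)|n|^{-\frac12}W_{\operatorname{sgn}n}(|n|y)e^{2\pi inx}.
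\end{equation*}
By Parseval's identity, the left-hand side of \eqref{eq:Cusp} is a fixed multiple of
\begin{equation*}
\sum_\pm\int_0^\infty|W_\pm(y)|^2\,\Sigma(y/Y)\,\frac{dy}{y^2}.
\end{equation*}
Comparing with $Y=1$ and using $\|f\|_{L^2}=1$ gives \eqref{eq:Cusp}.

For $h\in\Omega$ we have $y(gh)\geqslant y(g)/C$, and the map $h\mapsto gh$ from $\Omega$ to $X$ has multiplicity $O(y(g))$. Moreover, $\sum_k(1+k^2/T^2)^{-1}\lesssim T$. So \eqref{eq:LocallyConstant} and \eqref{eq:Cusp} yield
\begin{equation*}
N(g)^2\lesssim\int_\Omega N(gh)^2\,dh\lesssim y(g)\int_{y(g')\geqslant y(g)/C}N(g')^2\,dg'\lesssim T\,y(g)^{\frac35}.
\end{equation*}
For bounded $y(g)$, the last step uses only $\|\iota(\mathbf e_k)\|_{L^2}=1$. The lemma follows because $y^{9/10}$ is integrable at infinity with respect to $y^{-2}dy$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Subconvex}}
For $\{i,j,k\}=\{1,2,3\}$, let $c_k=(t_i+t_j-t_k)/T$. By \eqref{eq:NoDrop},
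\begin{equation}\label{eq:Parameters}
\kappa\leqslant|c_k|\leqslant2,\qquad c_1+c_2+c_3\geqslant1.
\end{equation}

\medskip
\noindent\emph{The test vector.} Let $O\subset(\R/\pi\Z)^3$ be the set of triples of distinct points in positive cyclic order. The group $G$ acts simply transitively on $O$. Consider
\begin{equation*}
P=|v_2\wedge v_3|^{-\frac12+iTc_1}\,|v_3\wedge v_1|^{-\frac12+iTc_2}\,|v_1\wedge v_2|^{-\frac12+iTc_3},\qquad v_j\in\R^2.
\end{equation*}
This function is $G$-invariant and homogeneous of degree $-1+2it_j$ in $v_j$. On the circle, $|v_i\wedge v_j|=|\sin(\theta_i-\theta_j)|$. The measure $|P|^2d\theta$ on $O$ is $G$-invariant, so it corresponds to a Haar measure. It does not depend on the $t_j$.

We fix a non-zero $b\in C_c^\infty(O)$ with $b\geqslant0$, supported in $(-\frac\pi2,\frac\pi2)^3$, and set $F=Pb$. For $g\in G$ we have $\pi(g)F=P\cdot b(\,\cdot\,g)$. Matrices of negative determinant reverse the cyclic order, so they do not contribute to \eqref{eq:Ichino}. Hence
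\begin{equation*}
\int_{\mathrm{PGL}_2(\R)}\langle\pi(g)F,F\rangle\,dg=c\,\Big(\int_Ob\,|P|^2\,d\theta\Big)^2,
\end{equation*}
which is a positive constant independent of the forms. By \eqref{eq:Ichino}, the first inequality of the theorem reduces to
\begin{equation}\label{eq:PeriodBound}
|\ell(F)|\lesssim_\kappa T^{\frac56}.
\end{equation}

\medskip
\noindent\emph{The estimate of the period.} We write $F=e^{iT\tilde S}b_1$, where $b_1=b|P|$ is a fixed smooth function and
\begin{equation*}
\tilde S=c_1\log|\sin(\theta_2-\theta_3)|+c_2\log|\sin(\theta_3-\theta_1)|+c_3\log|\sin(\theta_1-\theta_2)|.
\end{equation*}
Let $|k|=\max_j|k_j|$. For a large constant $C_2$ and $|k|>C_2T$, integration by parts gives $|\hat F(k)|\lesssim|k|^{-10}$. Since $|\iota_j(\mathbf e_{k_j})(g)|\leqslant(1+|k_j|)N_j(g)$, these terms contribute $O(T^{-1}N_1N_2N_3)$ to the integrand in \eqref{eq:Period}. The remaining terms add up to
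\begin{equation}\label{eq:MainTerm}
\frac1{\pi^3}\int e^{iT\tilde S}b_1\prod_{j=1}^3h_j(\theta_j)\,d\theta,\qquad h_j=\sum_{|m|\leqslant C_2T}\iota_j(\mathbf e_m)(g)\,\mathbf e_{-m}.
\end{equation}
By orthogonality, $\|h_j\|_{L^2}\lesssim N_j(g)$.

We substitute $x_j=\tan\theta_j$, so that $\sin(\theta_i-\theta_j)=(x_i-x_j)\cos\theta_i\cos\theta_j$. Up to functions of a single variable, the phase becomes
\begin{equation}\label{eq:LogPhase}
S=c_1\log|x_2-x_3|+c_2\log|x_3-x_1|+c_3\log|x_1-x_2|.
\end{equation}
The omitted terms only multiply the $h_j$ by functions of modulus one. The computation in the Appendix gives, for $\{i,j,k\}=\{1,2,3\}$,
\begin{equation}\label{eq:LogContact}
S_{ij}=\frac{c_k}{(x_i-x_j)^2},\qquad\mathfrak c(S)=2(x_1-x_2)(x_2-x_3)(x_3-x_1)\,\frac{c_1+c_2+c_3}{c_1c_2c_3}.
\end{equation}
The four quantities $c_1,c_2,c_3$, and $c_1+c_2+c_3$ correspond to the four factors of the conductor. By \eqref{eq:Parameters}, condition \eqref{eq:Nondegenerate} holds on the support of the amplitude, with a constant depending only on $\kappa$.

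Theorem \ref{thm:Oscillatory} now bounds \eqref{eq:MainTerm} by $T^{-2/3}N_1(g)N_2(g)N_3(g)$. By H\"older's inequality and Lemma \ref{lem:Sobolev},
\begin{equation*}
|\ell(F)|\lesssim_\kappa T^{-\frac23}\int_XN_1N_2N_3\,dg\lesssim T^{-\frac23+\frac32}=T^{\frac56}.
\end{equation*}
This is \eqref{eq:PeriodBound}. The second inequality of the theorem follows from Iwaniec's bound $L(1,\Ad\varphi_j)\lesssim_\varepsilon T^\varepsilon$, see \cite[Chapter 8]{Iwaniec}. \qed

\section*{Appendix: Calculation of the determinants}

Let $A=S_{23}$, $B=S_{13}$, and $C=S_{12}$, and let subscripts denote derivatives. The form $\vartheta$ has components $(A^{-1},B^{-1},C^{-1})$, and $\mathfrak c(S)=\vartheta\cdot\operatorname{curl}\vartheta$. Hence
\begin{equation*}
\mathfrak c(S)=\frac1A\Big(\frac{B_3}{B^2}-\frac{C_2}{C^2}\Big)+\frac1B\Big(\frac{C_1}{C^2}-\frac{A_3}{A^2}\Big)+\frac1C\Big(\frac{A_2}{A^2}-\frac{B_1}{B^2}\Big),
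\end{equation*}
that is,
\begin{equation*}
(ABC)^2\mathfrak c(S)=AC^2B_3-AB^2C_2+A^2BC_1-BC^2A_3+B^2CA_2-A^2CB_1.
\end{equation*}

Expanding the determinant of the matrix in \eqref{eq:Matrix}, we find
\begin{equation*}
\det\mathcal M(\Psi_0)=-AB\,VC+BC\,VA+AC\,VB-C^2\,VS_{33},
\end{equation*}
which is linear in $V$. For $V=X_3=A\partial_1-B\partial_2$, we have $VS_{33}=AB_3-BA_3$, and therefore
\begin{equation*}
\begin{split}
\det\mathcal M(\Psi_0)&=-AB(AC_1-BC_2)+BC(AA_1-BA_2)\\
&\quad+AC(AB_1-BB_2)-C^2(AB_3-BA_3).
\end{split}
\end{equation*}
The terms $ABCA_1$ and $-ABCB_2$ cancel, because $A_1=B_2=S_{123}$. The other six terms add up to $-(ABC)^2\mathfrak c(S)$, as claimed in Section \ref{section:Resonance}.

For the phase \eqref{eq:LogPhase}, let $p=x_2-x_3$, $q=x_3-x_1$, and $r=x_1-x_2$. Then $A=c_1/p^2$, $B=c_2/q^2$, and $C=c_3/r^2$. So $\vartheta=(p^2/c_1,q^2/c_2,r^2/c_3)$, and
\begin{equation*}
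\operatorname{curl}\vartheta=-2\Big(\frac q{c_2}+\frac r{c_3},\ \frac r{c_3}+\frac p{c_1},\ \frac p{c_1}+\frac q{c_2}\Big).
\end{equation*}
Since $p+q+r=0$, we obtain
\begin{equation*}
\mathfrak c(S)=-2\Big(\frac{pq(p+q)}{c_1c_2}+\frac{qr(q+r)}{c_2c_3}+\frac{rp(r+p)}{c_3c_1}\Big)=2pqr\,\frac{c_1+c_2+c_3}{c_1c_2c_3}.
\end{equation*}
This proves \eqref{eq:LogContact}. \qed

\end{document}
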